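\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\oM{{\overline{\mathcal{M}}}}
\def\M{\mathcal{M}}
\def\C{\mathbb{C}}
\def\d{\partial}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\B{\mathcal{B}}
\def\T{\mathcal{T}}
\def\LL{\mathfrak{L}}
\def\Loc{\mathrm{Loc}}
\def\Sym{\mathrm{Sym}}
\def\Hom{\mathrm{Hom}}
\def\Sp{\mathrm{Sp}}
\def\cl{\mathrm{cl}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{From Zwiebach invariants to quantum BCOV theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the BCOV theory of every compact Calabi-Yau manifold has a quantization in all genera in the sense of Costello and Li. It is obtained from a renormalized version of Zwiebach invariants on polyvector fields. We show that these invariants exist and are unique up to homotopy. They induce a canonical cohomological field theory whose genus zero potential is the one of Barannikov and Kontsevich.
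\end{abstract}

\maketitle

\section{Pre-introduction}

Losev and Shadrin~\cite{ls} wrote the Barannikov-Kontsevich potential~\cite{bk} as a sum over trivalent trees. They showed that the same sum over graphs with one loop solves Getzler's equation, provided that a supertrace identity, the $1/12$-axiom, holds. This was extended to all genera in~\cite{lss,sh}. These results need supertraces. So they do not cover the main example, the infinite-dimensional algebra of polyvector fields on a Calabi-Yau manifold, where graphs with loops have to be renormalized.

Costello and Li~\cite{cl1} gave a precise form to this problem. One asks for local counterterms such that the renormalized sum over graphs satisfies the quantum master equation. They conjectured that a canonical solution exists for every compact Calabi-Yau manifold, and they constructed it for elliptic curves. As far as we know, even existence has remained open in general, in particular for threefolds.

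We construct a canonical solution for all compact Calabi-Yau manifolds of all dimensions. The usual obstruction groups are of Gelfand-Fuks type, and we do not compute them. Following the idea of Zwiebach invariants, we ask for more: the amplitudes should be classes on the moduli spaces of curves that factorize up to homotopy. The obstruction groups of this stronger problem are zero.

\section{Introduction}

Bershadsky, Cecotti, Ooguri, and Vafa~\cite{bcov} proposed that the genus $g$ amplitudes of the $B$-model are the $g$-loop amplitudes of a field theory on the Calabi-Yau manifold $X$. Its fields are polyvector fields, and its equation of motion is the Kodaira-Spencer equation.

\subsection{Earlier work}
The quantization on an elliptic curve~\cite{cl1} reproduces the Gromov-Witten theory of the mirror curve~\cite{li}. Costello and Li also quantized the theory on flat space of odd dimension by coupling it to open strings~\cite{cl2}. Wang and Yan~\cite{wy} proved the convergence of Feynman integrals on K\"ahler manifolds and used it to define higher genus amplitudes of threefolds.

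A different approach starts from the derived category of a projective $X$ and gives the categorical enumerative invariants~\cite{c1,c2,ct}. It does not give a local field theory on $X$.

\subsection{Zwiebach invariants}
In~\cite{ls}, Zwiebach invariants on a bicomplex $(H,Q,G_-)$ are differential forms on real blow-ups of the moduli spaces of curves. They are closed, equivariant for rotations at the marked points, and factorize on the boundary. Contraction of an acyclic subbicomplex induces new invariants, and when both differentials vanish one gets Gromov-Witten invariants.

We use an algebraic version of this notion. Forms are replaced by the cohomology of boundary strata, equivariance is expressed by the differential $Q-\psi G_-$, and factorization holds up to coherent homotopy. Induction becomes the renormalization group flow. We do not need a comparison with the forms of~\cite{ls}.

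\subsection{Why the obstructions vanish}
Fix a curve $\Sigma$ of genus $g$ and a formal disc in $X$. The obstruction complex then becomes dual to the factorization homology of the algebra of polyvector fields over $\Sigma$. The Schouten bracket of linear generators is nondegenerate, and for this reason the homology is one-dimensional. When the curve moves, we get the compactly supported cohomology of $\M_g$. The degrees are such that only $H^0_c$ and $H^1_c$ can contribute to ambiguities and obstructions, and both are zero.

\subsection{Sources of the ideas}
The action of $Q-\psi G_-$ below is the infinitesimal Givental action. Its relation to dGBV algebras is due to Shadrin~\cite{sh} and Dotsenko, Shadrin, and Vallette~\cite{dsv}. The complex of strata goes back to Deligne and to Getzler and Kapranov~\cite{gk}. It was used to define homotopy cohomological field theories in~\cite{dsvv}.

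The induction on genus with local obstructions is Costello's method~\cite{c3}. That the factorization homology of a Weyl algebra is one-dimensional was observed by Markarian~\cite{mar}. Lemma~\ref{comm} is a version of Pirashvili's computation~\cite{pir} combined with the contractibility of the Ran space~\cite{bd}; we prove the form that we need. The principle that a nondegenerate genus zero theory controls all genera appears in other settings in~\cite{tel,bw}.

\subsection{What is not proved}
Of the two supplementary axioms in~\cite{cl1}, we prove the dilaton axiom and do not treat the string axiom. We do not compare our invariants with the categorical ones or with those of a mirror manifold.

\section{Construction}

The ground field is $\C$, and we use the Koszul sign rule throughout. An odd operator $O$ acts on a functional by $O\Phi=-(-1)^{\tilde\Phi}\,\Phi\circ O$. A superscript $(i)$ indicates the $i$-th input. Products of complexes are taken in each degree separately.

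\subsection{Polyvector fields}
Let $X$ be a compact connected K\"ahler manifold of dimension $d$ with a nowhere vanishing holomorphic $d$-form $\mathrm{vol}$. Put
$$H=\bigoplus_{p,q}\Omega^{0,q}(X,\Lambda^pT_X),$$
graded by $p+q$. Contraction with $\mathrm{vol}$ identifies $H$ with differential forms. Let $Q$, $G_-$, $Q^*$ correspond to $\bar\d$, $\d$, $\bar\d^*$, and put $\int a=\int_X(a\vdash\mathrm{vol})\wedge\mathrm{vol}$.

We recall the standard properties~\cite{bk,cl1}. The three operators have square zero, and $G_-$ anticommutes with $Q$ and $Q^*$. For the pairing $\int ab$, the operator $Q$ is graded skew-symmetric, and $G_-$ and $Q^*$ are graded symmetric. The operator $Q$ is a derivation. In coordinates with $\mathrm{vol}=dx_1\cdots dx_d$ we have $G_-=\sum_k\d_{x_k}\d_{\theta_k}$, where $\theta_k$ are the coordinate vector fields. In particular,
\begin{equation}\label{second}
G_-(a_1\cdots a_m)=\sum_iG_i+\sum_{i<j}G_{ij}.
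\end{equation}
Here $G_i$ is the term where $G_-$ acts on $a_i$, and $G_{ij}$ is the term with the bracket of $a_i$ and $a_j$.

Put $\Box=[Q,Q^*]$ and $G_+=\int_0^\infty Q^*e^{-L\Box}dL$. Let $\Pi_0$ be the projection to $H_0=\ker\Box\cong H^*(X,\Lambda^*T_X)$. All three operators vanish on $H_0$.

We write $[O]\in H\hat\otimes H$ for the kernel of a smoothing operator $O$. For $L>0$ let
$$K_L=[e^{-L\Box}],\qquad \mathcal{K}=K_L-dL\cdot(Q^*\otimes1)K_L .$$
The properties above show that $\mathcal{K}$ is symmetric of degree $2d$ and that
\begin{equation}\label{kernel}
(Q\otimes1+1\otimes Q+dL\,\d_L)\mathcal{K}=0,\qquad (G_-\otimes1)\mathcal{K}=(1\otimes G_-)\mathcal{K}.
\end{equation}

\subsection{Functionals}
A functional of arity $n\geq1$ is a continuous linear function on $H^{\hat\otimes n}$, that is, a distribution on $X^n$. We call it \emph{smooth} if, for each $i$, it is the pairing of the $i$-th input with a continuous $H$-valued multilinear function of the other inputs. We call it \emph{local} if it is the integral over $X$ of a polydifferential operator with smooth coefficients. Equivalently, it is smooth and supported on the small diagonal. Local functionals form a space $\Loc(n)$.

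Let $\I$ be the ideal of smooth functions on $X^n$ that vanish on the small diagonal. Fix a connection $\nabla$ on the bundle whose sections form $H$. There are two types of \emph{test operators} on $H^{\hat\otimes n}$:
\begin{enumerate}
\item[(i)] $\nabla_v^{(1)}+\dots+\nabla_v^{(n)}$, where $v$ is a vector field on $X$;
\item[(ii)] multiplication by $L^{-1/2}f$, where $f\in\I$.
\end{enumerate}
A family $\Phi[L]$ depending smoothly on $L>0$ is \emph{admissible} if for each $j\geq0$ there are $r$ and $N$ such that
\begin{equation}\label{adm}
|(\d_L^j\Phi[L])(Oa)|\leq C_O\,L^{-N}\|a\|_{C^r}\qquad(0<L\leq1)
\end{equation}
for every product $O$ of test operators. Admissible families form a space $\mathcal{A}(n)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{analysis}
\textup{(a)} The following operations preserve admissibility, as long as some input remains: applying a differential operator to an input; inserting a fixed element of $H$; contracting two inputs, of one family or of two families, with a kernel obtained from $K_L$ by differential operators.

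\textup{(b)} Every admissible family is the $L$-derivative of an admissible family.

\textup{(c)} The members of an admissible family are smooth, and for each $N$ they differ from local functionals by $O(L^N)$ as $L\to0$. A family independent of $L$ is admissible if and only if it is local.
\end{lemma}

\subsection{Graphs}
For a stable graph $\Gamma$ put $\oM_\Gamma=\prod_v\oM_{g(v),n(v)}$. Let $\det\Gamma$ be the top exterior power of the span of its edges, each edge having degree $1$. The space $\G(g,n)$ is spanned by the pairs
$$[\Gamma,\alpha],\qquad \alpha\in\det\Gamma\otimes H^*(\oM_\Gamma),$$
modulo linearity in $\alpha$ and isomorphisms. Here $\Gamma$ has genus $g$ and $n$ legs.

An edge $e$ gives a gluing map $\xi_e\colon\oM_\Gamma\to\oM_{\Gamma/e}$. The differential is
$$\rho[\Gamma,\alpha]=\frac12\sum[\Gamma',e\wedge\xi_e^*\alpha].$$
The sum is over all ways to degenerate a vertex by adding one oriented edge $e$, separating or not. By~\cite{del2}, this complex computes $\mathrm{gr}^WH_c^*(\M_{g,n})$.

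Let $i,j$ be two legs, of one graph or of two graphs. Joining them into an edge $e$ gives a graph $\Gamma_{ij}$. Define
$$e_{ij}[\Gamma,\alpha]=[\Gamma_{ij},e\wedge\alpha],\qquad \xi_{ij}[\Gamma,\alpha]=[\Gamma_{ij}/e,\xi_{e*}\alpha].$$
We also have the multiplications by $\psi$-classes at the legs. Operations that involve different legs supercommute, and $e_{ij}$ and $\psi_i$ supercommute with $\rho$. The intersection formula for boundary strata~\cite[Appendix A]{gp} gives
\begin{equation}\label{excess}
\rho\,\xi_{ij}-\xi_{ij}\,\rho=-e_{ij}(\psi_i+\psi_j).
\end{equation}
Indeed, the transversal intersections make up $\xi_{ij}\rho$. The self-intersection occurs with two orientations of the edge, which cancels the factor $1/2$.

\subsection{Gluing}
Let $\kappa_{ij}$ be the contraction of two inputs with $\mathcal{K}$. On the spaces $\G(g,n)\otimes\mathcal{A}(n)[dL]$ define the odd operators
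$$\delta=\rho+\sum_i\big(Q^{(i)}-\psi_iG_-^{(i)}\big),\qquad c_{ij}=\kappa_{ij}\big(e_{ij}-\xi_{ij}G_-^{(i)}\big).$$
We write $c_{ij}=c^L_{ij}+dL\cdot p^L_{ij}$. Terms without inputs are discarded.

\begin{lemma}\label{operad}
We have $\delta^2=0$ and $c_{ij}=c_{ji}$. The operators $c_{ij}$ anticommute with $\delta+dL\,\d_L$, and with each other for disjoint pairs of legs.
\end{lemma}

\begin{proof}
By~\eqref{kernel}, $\kappa_{ij}$ commutes with $\sum Q^{(k)}+dL\,\d_L$, and $\kappa_{ij}G_-^{(i)}=\kappa_{ij}G_-^{(j)}$. Hence $\kappa_{ij}G_-^{(i)}G_-^{(j)}=0$. The only terms left in the anticommutator of $\delta+dL\,\d_L$ and $c_{ij}$ are
$$-\kappa_{ij}(\rho\xi_{ij}-\xi_{ij}\rho)G_-^{(i)}-\kappa_{ij}e_{ij}(\psi_i+\psi_j)G_-^{(i)},$$
and they cancel by~\eqref{excess}. The other statements are immediate.
\end{proof}

\subsection{Equations}
Put
$$\mathfrak{g}=\prod_{g\geq0}\mathfrak{g}_g,\qquad \mathfrak{g}_g=\prod_{n\geq1,\ 2g-2+n>0}\big(\G(g,n)\otimes\mathcal{A}(n)\big)^{S_n}.$$
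We subtract $2d(g-1)$ from the natural degree on $\mathfrak{g}_g$. So an element of degree zero sends $a_1,\dots,a_n$ to degree $\sum\deg a_i+2d(g-1)$ in $\G(g,n)$. The \emph{Hodge weight} is the holomorphic degree of the cohomology class, minus the total polyvector degree of the inputs, minus $d(g-1)$. All our operations preserve it.

For $Z,Z'\in\mathfrak{g}$, let $cZ$ have the components $\frac12c_{n+1,n+2}Z_{g-1,n+2}$. Let $c(Z,Z')$ be the result of gluing one leg of $Z$ to one leg of $Z'$, summed over all distributions of the remaining legs and of the genus. We use the same notation for $c^L$ and $p^L$. For $Z$ of degree zero put
\begin{align*}
E(Z)&=(\delta+dL\,\d_L)Z-cZ-\tfrac12c(Z,Z),\\
D_Z&=\delta+dL\,\d_L-c-c(Z,\cdot).
\end{align*}
Lemma~\ref{operad} says that we have a dg modular operad with odd gluing maps. Its invariants form a shifted dg Lie algebra~\cite{bar}, and $E(Z)$ is the curvature of $Z$. Thus
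\begin{equation}\label{bianchi}
D_ZE(Z)=0,\qquad D_Z^2=-c(E(Z),\cdot).
\end{equation}
The equation $E(Z)=0$ has two components,
\begin{align}
\delta Z&=c^LZ+\tfrac12c^L(Z,Z),\label{me}\\
\d_LZ&=p^LZ+\tfrac12p^L(Z,Z).\label{rg}
\end{align}
We call them the \emph{master equation} and the \emph{flow equation}.

Denote by $Z^\bullet_{g,n}$ the component of $Z_{g,n}$ on the graph without edges. It takes values in $H^*(\oM_{g,n})$.

\subsection{Examples}
Let $Z^\cl$ be concentrated in genus zero and on graphs without edges, with
$$Z^\cl_{0,n}(a_1,\dots,a_n)=\int a_1\cdots a_n\in H^0(\oM_{0,n}).$$
The bracket $c^0(\cdot,\cdot)$ makes sense on local functionals: it composes polydifferential operators.

\begin{lemma}\label{classical}
$\delta Z^\cl=\frac12c^0(Z^\cl,Z^\cl)$.
\end{lemma}

\begin{proof}
The terms with $Q$ vanish, and the terms with one edge agree by associativity. For the other terms, number the legs by $0,\dots,m$. Boundary divisors $D_I$ correspond to proper subsets $I\subset\{1,\dots,m\}$ with $|I|\geq2$. Use the symmetry of $G_-$ to move it away from $a_0$, and apply~\eqref{second}. Comparing the coefficients of $G_{ij}$ and $G_i$, we need the identities
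$$\psi_0=\sum_{I\ni i,j}D_I,\qquad \psi_0+\psi_i=\sum_{I\ni i}D_I ,$$
which are standard.
\end{proof}

For comparison, take a finite-dimensional cyclic dGBV algebra, put $L=0$, and let $Z$ be its topological field theory. Since $\int_{\oM_{1,1}}\psi=1/24$, the terms with $G_-$ in the $(1,1)$-component of~\eqref{me} give
$$\tfrac1{24}\,\mathrm{str}\big(G_-(a)\cdot\big)=\tfrac12\,\mathrm{str}(G_-\circ a\cdot).$$
So the master equation contains a renormalized form of the $1/12$-axiom.

\section{Zwiebach invariants of a Calabi-Yau manifold}

\subsection{Definition}
A system of \emph{local Zwiebach invariants} is an element $Z\in\mathfrak{g}$ of degree and Hodge weight zero that satisfies~\eqref{me} and~\eqref{rg}, and whose genus zero part tends to $Z^\cl$ as $L\to0$.

A \emph{homotopy} is the same object with coefficients in differential forms on a segment $0\leq s\leq1$. The K\"ahler metric may depend on $s$. One replaces $Q$ by $Q+ds\,\d_s$ and $\Box$ by $[Q+ds\,\d_s,Q^*]$, and requires~\eqref{adm} for all $s$-derivatives with the same $r$ and $N$. Equations~\eqref{kernel} and Lemma~\ref{analysis} remain valid.

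\subsection{Theorem}
The main result of the paper is the following.

\begin{theorem}\label{main}
Every compact Calabi-Yau manifold $(X,\mathrm{vol})$ with a K\"ahler metric has a system of local Zwiebach invariants. Any two such systems, for the same or for different metrics, are homotopic.
\end{theorem}

\section{Quantum BCOV theory}

\subsection{Quantizations}
We recall the definition from~\cite{cl1}. A quantization of BCOV theory is a family $F[L]=\sum_g\hbar^gF_g[L]$ of formal functions on $H[[t]]$, modulo constants, with the following properties. Kernels are placed in the $t^0$-component.
\begin{enumerate}
\item It satisfies the renormalization group equation with the propagator $\int_\epsilon^L[G_-Q^*e^{-\ell\Box}]\,d\ell$.
\item It satisfies the quantum master equation
$$(Q-tG_-)F=\hbar\Delta_LF+\tfrac12\{F,F\}_L,$$
where $\Delta_L$ and the bracket are contractions with $[G_-e^{-L\Box}]$.
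\item As $L\to0$, it has an asymptotic expansion in local functionals.
\item The Taylor coefficient $F_{0,n}[L](t^{k_1}a_1,\dots,t^{k_n}a_n)$ tends to
$$\int_{\oM_{0,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\cdot\int a_1\cdots a_n .$$
\item If $a_i$ has type $(p_i,q_i)$, then $F_{g,n}(t^{k_1}a_1,\dots,t^{k_n}a_n)=0$ unless
$$\sum(p_i+k_i-1)=\sum(q_i+k_i-1)=(3-d)(g-1).$$
\end{enumerate}
The sign of the kernel in (2) varies in the literature. It is fixed by compatibility with (4).

Consider the variation of $F$ with Taylor coefficients
$$F_{g,n+1}(\,\cdot\,,t\cdot1)-(2g-2+n)F_{g,n}.$$
The \emph{dilaton axiom} says that it is homotopically trivial. This means that it is the image, under the linearization of (2), of a variation that preserves (1) and (3).

\begin{theorem}\label{bcov}
For any system $Z$ of local Zwiebach invariants, the formula
$$F_{g,n}[L](t^{k_1}a_1,\dots,t^{k_n}a_n)=\int_{\oM_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\,Z^\bullet_{g,n}[L](a_1,\dots,a_n)$$
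defines a quantization of BCOV theory that satisfies the dilaton axiom. Thus every compact Calabi-Yau manifold has a distinguished homotopy class of quantizations.
\end{theorem}

\subsection{Gromov-Witten invariants}
As in~\cite{ls}, a system of Gromov-Witten invariants, or a cohomological field theory, is a collection of $S_n$-equivariant maps $\Omega_{g,n}\colon H_0^{\otimes n}\to H^*(\oM_{g,n})$ that factorize on all boundary divisors.

\begin{theorem}\label{cohft}
The limits $\Omega_{g,n}=\lim_{L\to\infty}Z_{g,n}^\bullet[L]|_{H_0^{\otimes n}}$ exist. Together with the classes $\Omega_{g,0}=\frac1{2g-2}\pi_*(\psi_1\Omega_{g,1}(1))$, $g\geq2$, where $\pi$ forgets the marked point, they form a cohomological field theory on $H^*(X,\Lambda^*T_X)$. It depends only on $(X,\mathrm{vol})$. Its genus zero potential is the Barannikov-Kontsevich potential.
\end{theorem}

In particular, the renormalized potentials satisfy the WDVV and Getzler equations, and the equations given by all other relations among boundary strata.

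\section{Strategy of proofs}

For $g\geq1$, consider the complex
$$\LL_g=\prod_{n\geq1}\big(\G(g,n)\otimes\Loc(n)\big)^{S_n},\qquad D=\delta-c^0(Z^\cl,\cdot),$$
graded as $\mathfrak{g}_g$. All three theorems follow from one statement.

\begin{proposition}\label{vanishing}
$H^k(\LL_g)=0$ for all $g\geq1$ and $k\leq1$.
\end{proposition}

Let us write $D$ explicitly. Let $S$ be the set of legs and let $I\subset S$, $|I|\geq2$. Denote by $S/I$ the set where $I$ is replaced by one leg $*$, and put $a_I=\prod_{i\in I}a_i$. Let $e_I$ and $\xi_I$ be the two ways of gluing the class $1\in H^0(\oM_{0,|I|+1})$ to the leg $*$. Then $D=Q+D_0+D_1$, where
\begin{align}
(D_0J)_S(a)&=\rho J_S(a)-\sum_Ie_IJ_{S/I}(a_I,a_{S\setminus I}),\label{D0}\\
(D_1J)_S(a)&=-\sum_i\psi_i\big(G_-^{(i)}J_S\big)(a)+\sum_I\xi_I\big(G_-^{(*)}J_{S/I}\big)(a_I,a_{S\setminus I}).\label{D1}
\end{align}

These formulas make sense with $H$ replaced by the algebra
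$$A=\C[x_1,\dots,x_d,\theta_1,\dots,\theta_d],\qquad \deg x_k=0,\quad\deg\theta_k=1,\quad Q=0.$$
They also make sense with $\G(g,\cdot)$ replaced by any collection $N$ that has operations $\rho,\psi_i,e_I,\xi_I$ with the same relations. For a vector space $R$ we get a complex
$$C(N;R)=\prod_{n\geq1}\Hom_0\big(A^{\otimes n},N(n)\otimes R\big)^{S_n}.$$
Here $\Hom_0$ denotes the maps that vanish in large $x$-degree. We give this complex its natural degree, without a shift.

In Section~\ref{simplest} we compute its cohomology in the simplest case, when the curve of genus $g$ is fixed. In Section~\ref{general} we let the curve move, and then the point of $X$. In Section~\ref{proofs} we deduce the theorems.

We often use the following fact. For a complete decreasing filtration indexed by the natural numbers, such as the filtration by arity, both quasi-isomorphisms and the vanishing of cohomology in a given degree can be checked on the graded pieces.

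\section{The simplest case: a fixed curve}\label{simplest}

\subsection{The statement}
Let $\Sigma$ be a smooth projective curve of genus $g\geq1$. Let $\Sigma[n]$ be the Fulton-MacPherson compactification of its configuration space~\cite{fm}. Its boundary divisors are $D_I=\Sigma[S/I]\times\oM_{0,|I|+1}$, and its closed strata $\Sigma[n]_\tau$ correspond to forests $\tau$ of rational tails. Put
$$T(n)=\bigoplus_\tau\det\tau\otimes H^*(\Sigma[n]_\tau).$$
The operations $\rho,\psi_i,e_I,\xi_I$ are defined as before.

The ring $H^*(\Sigma[n])$ is generated by $H^*(\Sigma^n)$ and the classes $D_I$. So the mapping class group acts on $T(n)$ through an algebraic representation of $\Sp_{2g}$, and the operations are equivariant.

\begin{proposition}\label{fibre}
The cohomology of $C(T;R)$ is $R$, placed in degree $2gd$, with the trivial action of $\Sp_{2g}$.
\end{proposition}

\subsection{An auxiliary algebra}
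Let $W$ be the span of the $x_k$ and $\theta_k$. Put $B=\Sym(H_*(\Sigma)\otimes W)$, with $H_i(\Sigma)$ in degree $-i$. There is a tautological homomorphism of graded algebras
$$\phi\colon A\to H^*(\Sigma)\otimes B .$$
Write $\phi_i$ for its pull-back from the $i$-th factor of $\Sigma^n$, and $\Delta_{ij}$ for the class of a diagonal. Let $\Delta_B$ be the homogeneous second order operator on $B$ with constant coefficients such that
$$\Delta_B\big(\phi_1(w)\phi_2(w')\big)=\Delta_{12}\cdot G_-(ww'),\qquad w,w'\in W .$$

By Poincar\'e duality, in suitable generators $\Delta_B=\sum\d_y\d_\eta$, where every even generator $y$ is paired with one odd generator $\eta$. The cohomology of $(\C[y,\eta],\d_y\d_\eta)$ is spanned by $\eta$. So the cohomology of $B$ is spanned by the product of all odd generators. These are $H_1\otimes x_k$, $H_0\otimes\theta_k$, and $H_2\otimes\theta_k$, of degrees $-1$, $1$, and $-1$. Their product has degree $-2gd$ and is $\Sp_{2g}$-invariant.

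Let $B^\vee$ be the complex of linear maps $B\to R$ that, in each $\theta$-degree, vanish in large $x$-degree. The operator $\Delta_B$ lowers both degrees by one, so $B$ has a bihomogeneous contraction to its cohomology. This contraction acts on $B^\vee$. Hence the cohomology of $B^\vee$ is $R$ in degree $2gd$.

\subsection{The comparison map}
To $\beta\in B^\vee$ we associate the element of $C(T;R)$ that has no components with edges and is given by
\begin{equation}\label{comparison}
a_1\otimes\dots\otimes a_n\mapsto\beta\big(\phi_1(a_1)\cdots\phi_n(a_n)\big)\in H^*(\Sigma[n])\otimes R .
\end{equation}
It lies in $\Hom_0$, since the $\theta$-degree on $A^{\otimes n}$ is at most $nd$.

We check that~\eqref{comparison} is a chain map. On $D_I$, all $\phi_i$ with $i\in I$ coincide. So $D_0$ annihilates the image. Expand~\eqref{D1} by~\eqref{second} and use the projection formula. The coefficients of $G_{ij}$ and $G_i$ are
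$$\sum_{I\ni i,j}D_I=\Delta_{ij},\qquad -\psi_i+\sum_{I\ni i}D_I=-K_i ,$$
where $K_i$ is the canonical class of the $i$-th factor. The class $-K_i$ is the self-intersection of the diagonal. So these are exactly the coefficients obtained by applying $\Delta_B$ to $\phi_1(a_1)\cdots\phi_n(a_n)$.

\subsection{Commutative algebras}
For a commutative dg algebra $A'$, not necessarily unital, put
$$\mathcal{F}(A')=\bigoplus_{n\geq1}\big(T(n)^*\otimes A'^{\otimes n}\big)_{S_n}.$$
The differential is the sum of the internal differential and the transpose of $D_0$. The filtration by arity shows that $\mathcal{F}$ preserves quasi-isomorphisms.

\begin{lemma}\label{comm}
The map $\mathcal{F}(A)\to(B,0)$ given by~\eqref{comparison} is a quasi-isomorphism.
\end{lemma}

\begin{proof}
On unital commutative dg algebras, let $\Sigma\otimes(-)$ be the left adjoint to $H^*(\Sigma)\otimes(-)$. It sends $\Sym\,U$ to $\Sym(H_*(\Sigma)\otimes U)$, so $\Sigma\otimes A=B$. The right adjoint preserves surjections and quasi-isomorphisms. Hence $\Sigma\otimes(-)$ preserves quasi-isomorphisms of cofibrant algebras.

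Let $A'_+$ be $A'$ with a unit adjoined. Formula~\eqref{comparison} gives a natural map from $\mathcal{F}(A')$ to the augmentation ideal of $\Sigma\otimes A'_+$.

\emph{Step 1.} This map is a quasi-isomorphism for $A'=\Sym^{>0}U$ with zero differential. It suffices to consider the part that is multilinear in $w$ generators. The dual map is
\begin{equation}\label{partitions}
H^*(\Sigma^w)\to\Big(\bigoplus_\lambda T(\lambda),D_0\Big).
\end{equation}
Here $\lambda$ runs over the partitions of $\{1,\dots,w\}$, and the blocks label the points.

The cone of~\eqref{partitions} is obtained by applying $H^*$ to a finite diagram of smooth projective varieties over $\Sigma^w$. The arrows are inclusions of strata, projections that forget a tail, and the maps $\Sigma[\lambda]\to\Sigma^w$. The terms of the square of the differential cancel in pairs because the corresponding compositions of arrows are equal. So we may apply the de Rham complex to the same diagram. The two results are quasi-isomorphic. Indeed, for compact K\"ahler manifolds the quasi-isomorphisms $\Omega^*\leftarrow\ker d^c\to H^*$ of~\cite{dgms} are natural for holomorphic maps.

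The de Rham version is the complex of sections of a complex of fine sheaves on $\Sigma^w$. Its $\lambda$-summand resolves the extension by zero of the constant sheaf on the locus where the points coincide exactly according to $\lambda$. Consider the stalk at a point of this locus. The summands that do not refine $\lambda$ are zero. The strict refinements form an acyclic subcomplex. The $\lambda$-summand has cohomology $\C$, and the constant sheaf on $\Sigma^w$ maps to it isomorphically. So the cone is acyclic.

\emph{Step 2.} Forget the unit of $A$. Build a resolution $A'=(\Sym^{>0}U,\d)\to A$ by successively adjoining generators. Filter by the resolution degree and apply Step~1. We find that $\mathcal{F}(A)\simeq\mathcal{F}(A')$ is quasi-isomorphic to the augmentation ideal of $Y=\Sigma\otimes A'_+$, compatibly with the maps to $B$. It remains to show that $Y\to B\times\C$ is a quasi-isomorphism.

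\emph{Step 3.} For a cycle $z\in A'_+$ of degree zero, let $A'_+[z^{-1}]=A'_+[u,\eta]$ with $\d\eta=uz-1$. Choose a basis of $H_*(\Sigma)$ ordered by degree, with the point class numbered by $0$. Then $\Sigma\otimes A'_+[z^{-1}]$ is obtained from $Y$ by adjoining generators $u^\alpha,\eta^\alpha$ with
$$\d\eta^0=u^0z^0-1,\qquad \d\eta^\alpha=\pm z^0u^\alpha+(\text{terms with }u^\beta,\ \beta<\alpha).$$
So it is quasi-isomorphic to the localization of $Y$ at $z^0$.

Let the cycle $z\in A'$ represent the unit of $A$. Then $A'_+[z^{-1}]\simeq A$ and $A'_+[(1-z)^{-1}]\simeq\C$, and all these algebras are cofibrant. Hence the localizations of $Y$ at $z^0$ and $1-z^0$ are quasi-isomorphic to $B$ and $\C$. The class of $z^0$ is idempotent, so $H^*(Y)=B\times\C$.
\end{proof}

\subsection{Proof of Proposition~\ref{fibre}}
We show that the equivariant chain map~\eqref{comparison} is a quasi-isomorphism. Both sides are complete for the filtration by $\theta$-degree. So we may fix the $\theta$-degree $p$ and keep only $D_0$.

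The complex $(T(n),\rho)$ computes the weight-graded compactly supported cohomology of the configuration space. This space fibres over $\Sigma$ with smooth affine fibres of dimension $n-1$. So the arity $n$ piece has no cohomology in degrees below $n-1-p$, and in any given degree we may discard all large arities.

It follows that the cohomology is the direct sum of the cohomologies of the parts of fixed $x$-degree. On each of these parts our map is obtained by applying $\Hom(-,R)$ to a bihomogeneous component of the map in Lemma~\ref{comm}. This proves Proposition~\ref{fibre}.

\section{General case of Proposition~\ref{vanishing}}\label{general}

\subsection{Translations in genus one}
For $g=1$, define $\overline T(n)$ in the same way as $T(n)$, using the quotient $\Sigma[n]/\Sigma$ by translations. For $g\geq2$, put $\overline T=T$.

\begin{lemma}\label{translations}
The complex $C(\overline T;R)$ has no cohomology in degrees below $2gd$. The group $\Sp_{2g}$ acts trivially on its cohomology in degree $2gd$.
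\end{lemma}

\begin{proof}
Only $g=1$ needs an argument. A basis of $H_1(\Sigma)$ gives two anticommuting operators $\iota_1,\iota_2$ of degree $-1$ on $T(n)$. They supercommute with all our operations. Since $\Sigma[n]\cong\Sigma\times(\Sigma[n]/\Sigma)$, the space $T(n)$ is free over the exterior algebra on $\iota_1,\iota_2$, and $\overline T(n)$ is their common kernel.

Let $u_1,u_2$ have degree $2$. The inclusion
$$C(\overline T;R)\to\big(C(T;R)[[u_1,u_2]],\ D+u_1\iota_1+u_2\iota_2\big)$$
is a quasi-isomorphism. Indeed, this holds in each arity, where we have a bounded complex of free modules. By Proposition~\ref{fibre} and the $u$-adic filtration, the ideal $(u_1,u_2)$ has no cohomology in degrees below $2d+2$. So $C(\overline T;R)\to C(T;R)$ is an isomorphism on cohomology in degrees at most $2d$.
\end{proof}

\subsection{A moving curve}
Now we pass from one curve to the moduli space.

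\begin{lemma}\label{moving}
For $g\geq1$, the complex $C(\G(g,\cdot);R)$ has no cohomology in degrees at most $2gd+1$.
\end{lemma}

\begin{proof}
Call an edge a \emph{tail edge} if it separates a subgraph of genus zero, and a \emph{core edge} otherwise. Write $\rho=\rho'+\rho''$, where $\rho'$ adds a core edge.

Consider a component with $h$ core edges, $l$ tail edges, a cohomology class of degree $j$, and inputs of $\theta$-degree $p$. The differential preserves $\omega=j-2p$, and our complex is the product of its parts with fixed $\omega$. The degree of the component is
$$j+h+l-p=\omega+h+(l+p).$$
The operator $\rho'$ raises $h$ by one, and the rest of $D$ raises $l+p$ by one. So each part is a first quadrant bicomplex. It is therefore enough to prove the vanishing for $C(N;R)$, where $N=H(\G(g,\cdot),\rho')$.

Graphs with only core edges index the strata of a normal crossing divisor. Its complement is the space $\M^{rt}_{g,n}$ of curves with rational tails, and it is transversal to the strata of tails. By the weight spectral sequence~\cite{del2},
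$$N(n)=\bigoplus_\tau\det\tau\otimes\mathrm{gr}^WH_c^*(\M^{rt}_\tau).$$
Here $\M^{rt}_\tau\subset\M^{rt}_{g,n}$ is the closed stratum of the forest $\tau$. The operations are the natural pull-backs, Gysin maps, and multiplications by $\psi$-classes. They are morphisms of mixed Hodge structures up to Tate twist. By Deligne's functorial splitting over $\C$, we may omit $\mathrm{gr}^W$.

Put $\B=\M_g$ for $g\geq2$ and $\B=\M_{1,1}$ for $g=1$. Each $\M^{rt}_\tau$ is smooth and projective over $\B$; in genus one the map takes the Jacobian. The Leray spectral sequences degenerate~\cite{del1}. All operations come from morphisms between derived direct images on $\B$, so they preserve the Leray filtration. This is a finite filtration of $N$ with graded pieces
$$H^k_c(\B;\overline T(n))=\bigoplus_VH^k_c(\B;V)\otimes\Hom_{\Sp_{2g}}(V,\overline T(n)),\qquad 0\leq k\leq\dim_{\mathbb{R}}\B ,$$
where $V$ runs over irreducible representations.

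For given $n$, only finitely many $V$ occur. So the $k$-th graded piece of $C(N;R)$ is the product over $V$ of the multiplicity spaces of $V$ in the complexes $C(\overline T;R\otimes H^k_c(\B;V))$, shifted up by $k$. By Lemma~\ref{translations}, it can have cohomology in degree at most $2gd+1$ in only two cases: $k=0$, or $k=1$ and $V$ is trivial.

In the first case $H^0_c(\B;V)=0$, because $\B$ is connected and not compact. In the second case $H^1_c(\B;\C)=0$, because the Deligne-Mumford compactification of $\B$ has $H^1=0$ and a connected boundary.
\end{proof}

\subsection{A moving point of $X$}
Let $\mathcal{J}$ be the sheaf of differential operators from the bundle underlying $H$ to functions. It is a locally free left module over differential operators. The same holds for its tensor power $\mathcal{J}^{\otimes n}$ over functions, $n\geq1$. So the de Rham complex of $\mathcal{J}^{\otimes n}$ has cohomology only in the top degree $2d$, where it equals $\Loc(n)$; see~\cite[Chapter 5]{c3}.

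The differential $D$ acts by substituting polydifferential operators into the inputs. Hence $\LL_g$ is quasi-isomorphic to
$$\prod_{n\geq1}\Omega^*\big(X,(\G(g,n)\otimes\mathcal{J}^{\otimes n})^{S_n}\big)$$
with the sum of $D$ and the de Rham differential. A $j$-form with a coefficient of natural degree $m$ has degree
$$j-2d+m-2d(g-1)=j+m-2gd .$$

Filter by $j$. It suffices to show that, for each $j$, the differential $D$ is exact in natural degrees $m\leq2gd+1$. This differential is linear over functions on $X$. By a partition of unity, we may assume that a cocycle is supported in a chart with $\mathrm{vol}=dx_1\cdots dx_d$. In this chart $Q$, $G_-$, and the product have constant coefficients.

Let $R$ be the space of compactly supported $j$-forms on the chart. Our complex consists of $R$-valued multilinear functions of finite jets at a point. By the formal Dolbeault lemma, restriction to holomorphic polynomial polyvector fields is a quasi-isomorphism in each arity. So the complex is quasi-isomorphic to $C(\G(g,\cdot);R)$, and Lemma~\ref{moving} applies. This proves Proposition~\ref{vanishing}.

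\section{Proofs of the theorems}\label{proofs}

\subsection{Trees}
We first construct the genus zero part and identify the complex of its linear perturbations.

\begin{lemma}\label{trees}
The genus zero part of~\eqref{rg} has a unique solution $Z_0\in\mathfrak{g}_0$ with limit $Z^\cl$ at $L=0$. It satisfies the genus zero part of~\eqref{me}. For $g\geq1$, the complex
$$\T_g=\{J\in\mathfrak{g}_g:\d_LJ=p^L(Z_0,J)\}$$
with differential $\delta-c^L(Z_0,\cdot)$ is isomorphic to $\LL_g$ by the limit $L\to0$.
\end{lemma}

\begin{proof}
Call a family of smooth functionals \emph{regular} if its associated $H$-valued multilinear maps extend continuously to $L=0$. The operators $e^{-L\Box}$ tend to the identity on $H$. So regular families are closed under the brackets $c^L(\cdot,\cdot)$ and $p^L(\cdot,\cdot)$, and under integration from $0$ to $L$.

A bracket with a genus zero element raises the arity. So, by induction on arity, the equations
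$$\d_LZ_0=\tfrac12p^L(Z_0,Z_0),\qquad \d_LJ=p^L(Z_0,J)$$
have unique solutions with given local limits at $L=0$, and these solutions are regular.

They are admissible, again by induction on arity. The derivative of a component is admissible by Lemma~\ref{analysis}(a). By (b), the component differs from an admissible family by a constant. By (c), this constant is smooth, and letting $L\to0$ shows that it is supported on the diagonal. So it is local.

The lowest nonzero component of an element of $\T_g$ is constant, hence local. By induction on arity, every element of $\T_g$ is one of the solutions just constructed. Thus $\T_g\cong\LL_g$ as graded spaces.

By~\eqref{bianchi}, the genus zero part of $E(Z_0)$ solves the linear equation. Its limit is zero by Lemma~\ref{classical}, so it vanishes. Then~\eqref{bianchi} shows that $\T_g$ is a complex. Its differential tends to $D$ as $L\to0$.
\end{proof}

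\subsection{Proof of Theorem~\ref{main}}
Suppose that $Z_0,\dots,Z_{g-1}$ satisfy both equations in genera below $g$. In genus $g$, the right hand side of~\eqref{rg} in arity $n$ involves only lower genera and the terms $Z_{g,m}$ with $m<n$. By Lemma~\ref{analysis}(a,b), we can solve it by induction on $n$, in degree and Hodge weight zero.

Let $O$ be the genus $g$ part of $E(Z)$. It has no term with $dL$. By~\eqref{bianchi}, it is a cocycle of degree $1$ in $\T_g$. By Lemma~\ref{trees} and Proposition~\ref{vanishing}, it is the differential of some $J\in\T_g$, which can be taken of Hodge weight zero. Then $Z_g-J$ satisfies both equations in genus $g$. This proves existence.

Now take two systems, and join their K\"ahler metrics by a segment. Lemma~\ref{trees} holds over the segment with the same proof, and it gives a homotopy in genus zero. The complex $\LL_g$ is replaced by the complex of forms on the segment with values in $\LL_g$.

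Suppose that a homotopy is constructed in genera below $g$. Solve the flow equation in genus $g$ over the segment. At the two ends, this solution differs from the given systems by elements of $\LL_g$. Interpolating them linearly, we arrange that it has the prescribed ends.

The obstruction $O$ is now a cocycle of degree $1$ that vanishes at both ends. Integration over the segment identifies the corresponding cohomology group with $H^0(\LL_g)=0$. So we can remove $O$ without changing the ends. This proves Theorem~\ref{main}.

\subsection{The dilaton}
Define $\varpi\colon\G(g,n+1)\to\G(g,n)$ as follows. Multiply by $\psi_{n+1}$ and push forward along the map that forgets this leg at its vertex. If the vertex has type $(0,3)$, then $\psi_{n+1}=0$, and we set the result to zero.

The operator $\varpi$ commutes with $\rho$ by base change, and with $e_{ij}$ and $\xi_{ij}$ by functoriality. It commutes with $\psi_i$, since $\psi_{n+1}$ vanishes on the sections of the universal curve. We also have $Q1=G_-1=0$, and $2g-2+n$ is additive under gluing. Hence
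$$(\mathfrak{d}Z)_{g,n}=\varpi Z_{g,n+1}(\,\cdot\,,1)-(2g-2+n)Z_{g,n}$$
commutes with $\delta+dL\,\d_L$ and $c$, and is a derivation of the bracket. For a system of local Zwiebach invariants we get $D_Z(\mathfrak{d}Z)=0$. The genus zero part of $\mathfrak{d}Z$ vanishes, since its limit is $\mathfrak{d}Z^\cl=0$.

Consider the elements $J\in\prod_{g\geq1}\mathfrak{g}_g$ with $\d_LJ=p^LJ+p^L(Z,J)$. They form a complex with differential $D_Z$. By Lemma~\ref{analysis}(a,b), the graded pieces of its filtration by genus are the complexes $\T_g$. So its $H^0$ is zero, and
\begin{equation}\label{dilaton}
\mathfrak{d}Z=\delta\Theta-c^L\Theta-c^L(Z,\Theta)
\end{equation}
for some $\Theta$ in this complex.

\subsection{Proof of Theorem~\ref{bcov}}
The operators $\rho$ and $e_{ij}$ add an edge, and $\xi_{ij}$ preserves the number of edges. So the components of~\eqref{me} and~\eqref{rg} without edges involve only $Z^\bullet$. In them, the differential is $\sum(Q^{(i)}-\psi_iG_-^{(i)})$. The gluing is the push-forward to a boundary divisor, combined with contraction with $[G_-e^{-L\Box}]$ and $[G_-Q^*e^{-L\Box}]$ respectively.

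Multiply these equations by $\psi$-classes and integrate. The projection formula gives properties (2) and (1). Property (4) holds by the definition of $Z^\cl$. Property (5) holds because $Z$ has degree and Hodge weight zero. In the same way,~\eqref{dilaton} gives the dilaton axiom.

By Lemma~\ref{analysis}(c), $F[L]$ is local up to $O(L^N)$ for every $N$. To get the expansion (3) in the exact form of~\cite{c3,cl1}, we use Costello's existence theorem~\cite[Chapter 2]{c3}. It says that a solution of (1) and (3), given below $(g,n)$ in the lexicographic order, extends to $(g,n)$. The extension $F'_{g,n}$ consists of smooth functionals~\cite{cg}. The difference $F_{g,n}-F'_{g,n}$ is independent of $L$, smooth, and supported on the diagonal. So it is local, and (3) follows by induction. The same argument over the dual numbers applies to $\Theta$.

\subsection{Proof of Theorem~\ref{cohft}}
As $L\to\infty$, the kernels in $p^L$ decay exponentially with all derivatives, and $K_L\to[\Pi_0]$. By~\eqref{rg} and induction on $(g,n)$, the limits $Z[\infty]$ and $\Theta[\infty]$ exist.

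Restrict~\eqref{me} at $L=\infty$ to $H_0$. All terms with $Q$ and $G_-$ disappear. The component with one edge says that the pull-back of $\Omega_{g,n}$ to a boundary divisor is the contraction of the corresponding classes $\Omega$ with $[\Pi_0]$. This is factorization for $n\geq1$.

The component of~\eqref{dilaton} without edges gives
$$\varpi\,\Omega_{g,n+1}(\,\cdot\,,1)=(2g-2+n)\,\Omega_{g,n}.$$
Applying $\varpi$ to the factorization of $\Omega_{g,1}(1)$, we get factorization for $n=0$.

By Lemma~\ref{trees}, $\Omega_{0,n}$ is a sum over stable trees, with $Z^\cl$ at the vertices and $[G_-G_+]$ on the edges. Each tree is multiplied by the class of its stratum. Only trivalent trees contribute to the integral over $\oM_{0,n}$. Their sum is the Barannikov-Kontsevich potential~\cite[Appendix]{ls}.

It remains to show that a homotopy does not change $\Omega$. Over the segment, $G_-$ still commutes with the heat operator. By Duhamel's formula, the kernels that contain $G_-$ still decay exponentially. So $Z^\bullet[\infty]$ exists and is annihilated by
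$$ds\,\d_s+\sum_i\big(Q^{(i)}-\psi_iG_-^{(i)}\big).$$

Let $a_s$ be the harmonic representatives of a fixed Dolbeault class. By the $\d\bar\d$-lemma, $\d_sa_s=QG_-b_s$ for a smooth family $b_s$. The element $a_s+ds\,G_-b_s$ is annihilated by $Q+ds\,\d_s$ and by $G_-$. The value of $Z^\bullet[\infty]$ on such elements is a closed form on the segment. Its $0$-form part is the value of $\Omega$, which is therefore independent of $s$. By Theorem~\ref{main}, $\Omega$ depends only on $(X,\mathrm{vol})$.

\appendix

\section{Admissible families}

Here we prove Lemma~\ref{analysis}. The commutator of test operators of types (i) and (ii) has type (ii). So a product of test operators is a sum of terms $L^{-m/2}Pf$. Here $P$ is a product of operators of type (i), and $f$ is a product of $m$ elements of $\I$.

\subsection{Operations}
Take a differential operator of order $k$. Its iterated commutator with test operators, $m$ of which have type (ii), is $L^{-m/2}$ times an operator of order at most $k-m$. So composition with it changes $r$ and $N$ in~\eqref{adm} by at most $k$ and $k/2$.

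Let $k_L$ be obtained from $K_L$ by differential operators and $L$-derivatives. We use the heat kernel expansion~\cite[Chapters 2 and 9]{bgv}. Up to a remainder of arbitrarily high order in $L$ in any $C^r$ norm, $k_L$ is a finite sum of terms
$$L^{-b}\,L^{-m/2}f\,u\,\exp(-\mathrm{const}\cdot\mathrm{dist}^2/L).$$
Here $f\in\I^m$, the section $u$ is smooth and supported near the diagonal, and $b$ is bounded above. Test operators, and $\d_s$ in the case of a family of metrics, preserve this form and the bound on $b$. The $C^r$ norm of such a term is $O(L^{-b-r/2})$. So for each $r$ we have $\|Ok_L\|_{C^r}=O(L^{-N})$, with $N$ independent of the product $O$ of test operators.

A contraction has the form $a\mapsto\Phi(k_L\otimes a)$ or $a\mapsto(\Phi\otimes\Psi)(k_L\otimes a)$. An operator of type (i) on $a$ equals the same operator on all inputs, minus the one on $k_L$. A function that vanishes on the diagonal of the remaining inputs vanishes on the total diagonal. So it is a combination, with smooth coefficients, of functions that vanish on the diagonal for $\Phi$, for $\Psi$, or for $k_L$.

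Thus all test operators can be moved to $\Phi$, $\Psi$, and $k_L$, and~\eqref{adm} follows. The insertion of a fixed section is treated in the same way. This proves (a).

\subsection{Taylor expansion}
Choose a tubular neighbourhood of the diagonal that is fibred by the first coordinate $x_1$, and trivialize the bundle along its fibres. Let $\sigma a$ be the Taylor polynomial of $a$ of order less than $M$ along the fibres, multiplied by a cut-off function. The operator $\sigma$ is linear over functions of $x_1$. It annihilates sections with coefficients in $\I^M$, and it is the identity modulo such sections.

Operators of type (i) preserve these sections. So any nontrivial iterated commutator $\sigma'$ of $\sigma$ with them is linear over functions of $x_1$, annihilates these sections, and takes values in them. It is therefore determined by the $(M-1)$-jet of $a$ along the fibres. For $\sigma'$, and also for $1-\sigma$ by Taylor's formula, the image of $a$ is a finite sum
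\begin{equation}\label{taylor}
\sum f_jb_j,\qquad f_j\in\I^M,\qquad\|b_j\|_{C^r}\leq C\|a\|_{C^{r+2M}},
\end{equation}
where the $f_j$ do not depend on $a$.

\subsection{Integration}
Let $\Psi$ satisfy~\eqref{adm} for $j=0$ with constants $r,N$. Take $M\geq2N$ and put
$$\Phi[L](a)=\int_0^L\Psi[\ell](a-\sigma a)\,d\ell-\int_L^1\Psi[\ell](\sigma a)\,d\ell .$$
The first integrand is bounded by~\eqref{taylor}, and $\d_L\Phi=\Psi$. We have to estimate $\Phi[L](L^{-m/2}Pfa)$.

If $m\geq M$, then $\sigma Pfa=0$ and $\Psi[\ell](Pfa)=O(\ell^{m/2-N})\|a\|_{C^r}$. So the value is $O(L^{1-N})\|a\|_{C^r}$.

If $m<M$, absorb $f$ into $a$, at the cost of a factor at most $L^{-M/2}$. Commute $\sigma$ to the right of $P$. By~\eqref{taylor}, the first integrand is $O(1)$ and the second one is $O(\ell^{-N})$, both in terms of $\|a\|_{C^{r+2M}}$.

In both cases the exponents do not depend on $P$, $f$, or $m$. This proves (b).

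\subsection{Locality}
Fix $L$. Operators of type (i) do not raise the order of the distribution $\Phi[L]$. So its wave front set is annihilated by all diagonal vector fields. In particular, it contains no covector with only one nonzero component. Hence $\Phi[L]$ is smooth, and $\Phi[L]\circ\sigma$ is local. By~\eqref{taylor}, their difference is $O(L^{M/2-N})$, and $M$ is arbitrary. If $\Phi$ does not depend on $L$, this shows that it is local.

Conversely, composition with an operator of type (i) does not raise the order of a local functional, by integration by parts. Composition with $f\in\I$ lowers it. So local functionals are admissible. This proves (c) for $L\leq1$. For $L>1$ we understand admissibility to include the same estimate~\eqref{adm} on compact intervals of $L$, and all the arguments above apply without change.

\end{document}
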